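\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1.}}

\title{Reachable states for parabolic Cauchy problems\\ with rough coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly which states can be reached by a uniformly parabolic equation $\partial_tu=(-1)^{m+1}\dv_m(a\nabla^mu)$ when the bounded measurable coefficient $a(t,x)$ is at our disposal. For real scalar equations of order at least four, and for complex equations and real symmetric systems of order two, the answer is the same in every dimension: a nonconstant periodic datum $f$ can be driven to $g$ if and only if $g$ has the same mean, has smaller $L^2$ norm, and lies in $H^s$ for some $s>0$. For real scalar equations of order two in dimension $n\ge2$, the condition is that $g$ be H\"older continuous and strictly majorized by $f$. On $\R^n$, every function with such smoothness is a time slice of a solution with smooth data. Thus the De Giorgi--Nash theorem and the self-improving estimates for systems have exact converses. In particular, Zato\'n's $L^p$ bounds for propagators near $p=2$ extend to no fixed $p\neq2$, even for $\partial_tu+\partial_x^2(a\,\partial_x^2u)=0$ with real $a$.
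\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setup and main result}
Let $n,m\ge1$ and let $E$ be a Euclidean space. We study $E$-valued weak solutions of
\begin{equation}\label{eq:pde}
\partial_tu=(-1)^{m+1}\dv_m\big(a(t,x)\nabla^mu\big),
\end{equation}
where $a(t,x)$ is a linear map of $E$, applied to each partial derivative of order $m$. Throughout, one of the following four classes is fixed.
\begin{itemize}
\item[(A)] $m\ge2$, $n\ge1$, $E=\R$, and $a$ is a positive number.
\item[(B)] $m=1$, $n\ge1$, $E=\mathbb C\simeq\R^2$, and $a$ is a complex number with positive real part.
\item[(C)] $m=1$, $n\ge1$, $E=\R^N$ with $N\ge2$, and $a$ is a positive definite symmetric matrix.
\item[(D)] $m=1$, $n\ge2$, $E=\R$, and $a$ is a positive number.
\end{itemize}
A measurable coefficient with values in the class is \emph{$K$-admissible} if $av\cdot v\ge K^{-1}|v|^2$ and $|av|\le K|v|$ for all $v\in E$. It is \emph{admissible} if this holds for some $K$. The propagator $u(0)\mapsto u(1)$ is denoted by $\Gamma_a$.

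Regularity theory and energy estimates give necessary conditions for $g=\Gamma_af$. We show that they are sufficient. Let $\T^n=\R^n/2\Z^n$, and write $\bar f$ for the mean of $f$ on $\T^n$. For $0<s<1$ we use the following notation.
\begin{itemize}
\item In (A)--(C), $q=2$ and $X^s=H^s$. We write $g\preceq f$ if $\bar g=\bar f$ and $\|g\|_2\le\|f\|_2$.
\item In (D), $q=\infty$ and $X^s$ is the space of bounded $s$-H\"older functions. We write $g\preceq f$ if $\bar g=\bar f$ and $\int(g-k)_+\le\int(f-k)_+$ for all $k\in\R$. This is majorization in the sense of Hardy, Littlewood and P\'olya.
\end{itemize}

\begin{theorem}\label{thm:torus}
For $f,g\in L^2(\T^n;E)$ the following are equivalent.
\begin{enumerate}
\item[(i)] There is an admissible coefficient $a$ on $(0,1)\times\T^n$ with $\Gamma_af=g$.
\item[(ii)] $g\in X^s$ for some $s\in(0,1)$, and $\bar g+\mu(g-\bar g)\preceq f$ for some $\mu>1$.
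\end{enumerate}
\end{theorem}

In (A)--(C), and for nonconstant $f$, the second condition in (ii) just says that $\bar g=\bar f$ and $\|g\|_2<\|f\|_2$. On the whole space we characterize the time slices of solutions, with ellipticity depending only on their smoothness.

\begin{theorem}\label{thm:space}
\begin{enumerate}
\item[(i)] For every $s\in(0,1)$ there is $K$ with the following property. Every $g\in X^s(\R^n;E)$ equals $\Gamma_af$ for a $K$-admissible $a$ and a smooth $f\ne0$ whose derivatives of all orders $k\ge0$ lie in $L^q(\R^n)$.
\item[(ii)] Conversely, for every $K$ there is $s\in(0,1)$ such that $\Gamma_a$ maps $L^q(\R^n)$ into $X^s(\R^n)$ for all $K$-admissible $a$.
\end{enumerate}
\end{theorem}

For example, the real equation $\partial_tu+\partial_x^2(a\,\partial_x^2u)=0$ can turn smooth data into the indicator function of an interval, into a function that is unbounded on every interval, or into zero. In class (D), every bounded H\"older function is a time slice of a solution of a uniformly parabolic isotropic heat equation.

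\subsection{Previous results on non-autonomous Cauchy problems}
For real scalar equations of order two, solutions are H\"older continuous and the fundamental solution obeys Gaussian bounds \cite{DG,Nash,Aronson}. For complex equations and systems, Auscher, Monniaux and Portal \cite{AMP} built a theory of the $L^p$ Cauchy problem in which uniform $L^p$ bounds for the propagators are a key hypothesis. Zato\'n \cite{Z} extended it to all orders and established well-posedness in tent spaces; see \cite{Hou} for later developments. It is also proved in \cite{Z} that the $L^p$ bounds hold for $|p-2|<\eps$, with $\eps$ depending on the ellipticity. This rests on a self-improving property of solutions, which for $m=1$ goes back to \cite{NS,ABES}.

The limits of this theory have been explored through individual examples. Singular solutions of complex second order equations were found by Frehse and Meinel \cite{FM} for $n\ge3$, by Mooney \cite{M2} for $n\ge2$ (see \cite{M1} for symmetric systems in the plane), and by Auscher, Egert and Kosmala \cite{AEK} for $n=1$. The papers \cite{M2,AEK} are the closest to ours. Their solutions are self-similar, with a point singularity that comes arbitrarily close to what the energy estimate allows. Miller \cite{Miller} disproved backward uniqueness for real second order equations in two space dimensions.

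For real scalar equations of higher order with \emph{time-independent} coefficients, Davies proved Gaussian bounds when $n<2m$ \cite{D95} and gave counterexamples when $n>2m$ \cite{D97}. We know of no earlier singular solution in class (A) with $n\le2m$, and of no earlier description of the set of time slices in any of the four classes.

\subsection{Uniform boundedness of propagators}
Let $\Gamma(t,s)$ be the propagator from time $s$ to time $t$.

\begin{corollary}\label{cor:ubc}
In each of the classes (A)--(C), and for every $p_0>2$, there is an admissible coefficient on $(0,\infty)\times\R^n$ such that $\Gamma(1,0)$ is unbounded on $L^p$ for all $p\in[p_0,\infty]$, and $\Gamma(2,1)$ is unbounded on $L^p$ for all $p\in[1,p_0']$.
\end{corollary}

In class (B) this is essentially contained in \cite{M2,AEK}. Every class of real or complex systems of a given order and size contains one of (A)--(C) as a diagonal block, except for real scalar equations of order two. Hence, in every dimension, these are the only ones for which the range of exponents in \cite{Z} can be made independent of the ellipticity.

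\subsection{Ansatz}
The proof has two parts. First we allow the ellipticity to degenerate and steer solutions approximately. In class (A), a coefficient that is very large except near finitely many hyperplanes projects the solution onto a space of splines. If the hyperplanes move slowly, the solution follows this space without losing energy. This works because $s\mapsto(x-s)_+^{m-1}$ is differentiable in $L^2$ exactly when $m\ge2$. After a closed loop the solution has been rotated, and we show that all rotations occur. In (B) and (C) we use elastic collisions between neighbouring cells instead, and in (D) a counter-current exchange of heat.

Second, we iterate through the scales with fixed ellipticity. At each scale the solution is a smoothed copy of $g$ plus small wave packets. The energy of the packets is spent on the next frequency band of $g$, on the packets of the next scale, and on removing the previous error. By compactness, finitely many coefficient patterns suffice for all scales and positions.

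Several ingredients are borrowed. Transport by repeated projection is the Zeno effect \cite{MS}, and the limit is Kato's adiabatic transport \cite{Kato}. Generating rotations from curvature is the idea of \cite{AS}, used for control in \cite{ZR}. High contrast limits were used to realize general elastic energies in \cite{CS}. Rearrangement by purely diffusive operations appears in \cite{KF}. Correcting errors at ever finer scales is in the spirit of \cite{Nash54}.

\subsection{Structure of the paper}
Section \ref{sec:review} collects notation and quoted results. Section \ref{sec:apriori} proves the necessary conditions and a lemma on degenerate coefficients. Approximate steering is the subject of Section \ref{sec:steer}. Section \ref{sec:step} carries out one step of the iteration, and Section \ref{sec:exact} completes the proofs. One computation with splines is placed in the Appendix.

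\subsection{Remarks}
The dependence of $K$ on $s$ comes from compactness and is not quantified. On $\R^n$ we prescribe the final state only. Real second order equations in one dimension are excluded because they do not increase the number of sign changes, so Theorem \ref{thm:torus} fails for them.

\section{Review}\label{sec:review}

\subsection{Notation}
We write $\nabla^mu$ for the full tensor of derivatives of order $m$, so that $\dv_m\nabla^m=\Delta^m$. The space of $E$-valued polynomials of degree less than $m$ is $\cP$. For an open cube $B$, $L^2_0(B)$ is the orthogonal complement of $\cP$ in $L^2(B)$, and its elements are extended by zero. The space $L^2_0(\T^n)$ consists of the functions of mean zero. All inner products are real. Constants $C$ may depend on $n$, $m$ and $E$.

On a cube we define $\preceq$ as on the torus, but replace $\bar g=\bar f$ by $f-g\in L_0^2(B)$. In all cases the set $\{g:g\preceq f\}$ is convex.

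\begin{lemma}\label{lem:small}
Let $\Omega$ be a cube or $\T^n$ and let $0\ne\phi\in L_0^2(\Omega)$. There is $\eps_*>0$ such that $g\preceq f$ whenever $\|f-\phi\|_q\le\eps_*$, $\|g\|_q\le\eps_*$ and $f-g\in L_0^2(\Omega)$.
\end{lemma}

\begin{proof}
In (A)--(C) take $\eps_*=\|\phi\|_2/2$. In (D) choose $\eps_*$ with $2\eps_*|\Omega|\le\int(\phi-2\eps_*)_+$. This gives $\int(g-k)_+\le\int(f-k)_+$ for $|k|\le\eps_*$. For $k>\eps_*$ the left side vanishes, and for $k<-\eps_*$ it equals $\int(f-k)$.
\end{proof}

\subsection{Propagators}
Let $\Omega$ be a cube or $\T^n$, let $a$ be admissible and $f\in L^2(\Omega)$. By Lions' theorem \cite[Chap.~XVIII]{DL} there is a unique $u\in L^2(0,1;H^m(\Omega))\cap C([0,1];L^2(\Omega))$ with $u(0)=f$ and
\begin{equation}\label{eq:weak}
\frac{d}{dt}\langle u,v\rangle=-\int_\Omega a\nabla^mu\cdot\nabla^mv\qquad\text{for all }v\in H^m(\Omega).
\end{equation}
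On a cube this imposes the natural boundary conditions. We have
\begin{equation}\label{eq:energy}
\|\Gamma_af\|_2^2+2\int_0^1\!\!\int_\Omega a\nabla^mu\cdot\nabla^mu=\|f\|_2^2,\qquad \Gamma_af-f\in L_0^2(\Omega).
\end{equation}
On a cube, $\Gamma_a$ fixes $\cP$. A linear change of time multiplies $a$ by a constant, so the length of the time interval is irrelevant, and a product of propagators is a propagator. We write $S_\tau$ for the propagator with $a\equiv\tau$. On $\Omega$ it is compact and tends strongly to the identity as $\tau\to0$.

On $\R^n$ put $\omega=\exp(-2\sqrt{1+|x|^2})$ and $\cH=\{f:\omega f\in L^2\}$. Since $|\nabla^k\omega|\le C_k\omega$, Lions' theorem applied to $\omega u$ gives, for $f\in\cH$, a unique solution with $\omega u\in L^2(H^m)\cap C(L^2)$. This class contains the energy solutions, the periodic solutions and $\cP$. Here $S_\tau=e^{-\tau(-\Delta)^m}$ is a convolution whose kernel, with all its derivatives, decays faster than exponentially.

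\subsection{Quoted results}
\begin{itemize}
\item[(R1)] \cite[Section 8.2]{Z} For every $K$ there are $\alpha\in(0,\frac12]$ and $C_K$ such that every weak solution on $(0,\infty)\times\R^n$ with $K$-admissible coefficient satisfies, for $t,t'\in(\frac12,2)$ and $x\in\R^n$,
\[
\|u(t)-u(t')\|_{L^2(B(x,1))}\le C_K|t-t'|^\alpha\|u\|_{L^2((1/4,4)\times B(x,2))}.
\]
\item[(R2)] \cite{Nash,Aronson} In class (D), $\Gamma_a$ maps $L^\infty(\R^n)$ and $L^2(\T^n)$ into $X^s$ for some $s=s(n,K)$. On $\T^n$ it has a kernel that is bounded below by a positive constant.
\item[(R3)] In class (D), $g\preceq f$ if and only if $g=\Theta f$ for a doubly stochastic operator $\Theta$ \cite{Ryff}. If $y$ is the image of $x\in\R^k$ under a doubly stochastic matrix, then $y$ is obtained from $x$ by finitely many maps $(1-\theta)I+\theta\Pi$, with $\theta\in[0,1]$ and $\Pi$ a transposition \cite[Chap.~II]{HLP}.
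\end{itemize}

\section{A priori estimates}\label{sec:apriori}

\subsection{Necessary conditions}
\begin{proof}[Proof of Theorem \ref{thm:space}(ii) and of (i)$\Rightarrow$(ii) in Theorem \ref{thm:torus}]
Let $g=\Gamma_af$ and consider (A)--(C). Extend $a$ by $1$ for $t>1$. Squaring (R1) and integrating in $x$ gives $\|u(t)-g\|_2\le C_K|1-t|^\alpha\|f\|_2$ for $t\in(\frac12,1)$. The average $u_h$ of $u$ over $(1-h,1)$ therefore satisfies
\[
\|u_h-g\|_2\le C_Kh^\alpha\|f\|_2,\qquad\|\nabla^mu_h\|_2\le C_Kh^{-1/2}\|f\|_2 .
\]
Taking $h=\rho^{-m}$, we see that the part of $g$ with frequencies above $\rho\geq2$ has norm $O(\rho^{-m\alpha})$. Hence $g\in H^s$ for $s<m\alpha$. On $\T^n$, \eqref{eq:energy} gives $\bar g=\bar f$, and $\|g\|_2<\|f\|_2$ unless $f=g$ is constant.

In (D) the smoothness is (R2). On $\T^n$, both $\Gamma_a$ and its adjoint fix constants. By the lower bound for the kernel, $g=\theta\bar f+(1-\theta)\Theta f$ with $\theta\in(0,1)$ and $\Theta$ doubly stochastic. Take $\mu=(1-\theta)^{-1}$.
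\end{proof}

\subsection{Degenerate coefficients}
A \emph{schedule} of length $M$ consists of the following data. For each $j=1,\dots,M$ there is a family of \emph{active} open cubes of side $3/2$ in $\R^n$, with disjoint closures. For each active cube $B$ there is a $K$-admissible coefficient on $(j-1,j)\times B$.

For $\delta\in[0,1]$ let $a^\delta$ be the given coefficient on the active cubes and $\delta$ elsewhere. If $\delta>0$, let $u$ be the solution with datum $f\in\cH$. If $\delta=0$, let $u$ evolve by \eqref{eq:weak} on each active cube and stay constant in time elsewhere. In both cases put
\begin{equation}\label{eq:flux}
\Gamma^\delta f=u(M),\qquad\Phi^\delta f=(-1)^{m+1}\int_0^Ma^\delta\nabla^mu\,dt,\qquad\text{so that}\quad\Gamma^\delta f=f+\dv_m\Phi^\delta f.
\end{equation}
Note that $\Phi^\delta$ vanishes on $\cP$.

\begin{lemma}\label{lem:leak}
Consider a sequence of schedules with the same $M$, $K$ and active cubes. Suppose that on each active cube their coefficients eventually coincide with those of a fixed schedule. Let $\delta_i\in[0,1]$ tend to $0$ and let $f_i\rightharpoonup f$ in $\cH$. Then $\Gamma_i^{\delta_i}f_i\rightharpoonup\Gamma^0f$ and $\Phi_i^{\delta_i}f_i\rightharpoonup\Phi^0f$ weakly in $\cH$.
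\end{lemma}

\begin{proof}
By induction we may take $M=1$. Let $A$ be the union of the active cubes, and let $\beta=1$ on $A$ and $\beta=\delta$ elsewhere. Testing with $\omega^2u$ gives
\[
\frac d{dt}\|\omega u\|_2^2+c_K\int\beta\omega^2|\nabla^mu|^2\le C_K\sum_{k<m}\int\beta\omega^2|\nabla^ku|^2 .
\]
We apply the interpolation inequality $\|\nabla^ku\|_2^2\le\eps\|\nabla^mu\|_2^2+C_\eps\|u\|_2^2$ on each active cube and, multiplied by $\delta$, on each cube of the unit lattice. Since $\beta\le1_A+\delta\le2\beta$, the derivatives on the right can be absorbed. Gr\"onwall's inequality then yields
\[
\sup_t\|\omega u(t)\|_2^2+\int_0^1\!\!\int\beta\omega^2|\nabla^mu|^2\le C_K\|\omega f\|_2^2,
\]
uniformly in $\delta$. So the sequences in the statement are bounded in $\cH$.

Along a subsequence, $u_i\rightharpoonup u$ and $u_i(1)\rightharpoonup w$. Moreover $\nabla^mu_i\rightharpoonup\nabla^mu$ on each active cube, and $\delta_i\nabla^mu_i\to0$ off $A$. For $\varphi\in C_c^\infty([0,1]\times\R^n)$ we obtain
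\[
\int w\cdot\varphi(1)-\int f\cdot\varphi(0)-\iint u\cdot\partial_t\varphi+\int_0^1\!\!\int_Aa^0\nabla^mu\cdot\nabla^m\varphi=0 .
\]
Taking $\varphi$ supported away from $\overline A$ shows that $u(t)=w=f$ off $A$. Hence the contributions of $\R^n\setminus A$ cancel for every $\varphi$. What remains is \eqref{eq:weak} on each active cube, with initial value $f$ and final value $w$. Uniqueness identifies the limits.
\end{proof}

\section{Approximate steering}\label{sec:steer}

Let $\Omega$ be a cube or $\T^n$. Let $\cG$ be the closure, in the weak operator topology on $L^2(\Omega)$, of the set of all $\Gamma_a$ with $a$ admissible. It is a compact metrizable set of contractions. It is closed under products, because multiplication is separately continuous. Write $f\leadsto g$ if $g\in\cG f$. This relation is transitive, and $\cG f$ is weakly closed.

\begin{proposition}\label{prop:steer}
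If $g\preceq f$, then $f\leadsto g$. Consequently, for every $\eta>0$ there is an admissible $a$ with $\|\Gamma_af-g\|_2<\eta$. If $\Omega=\T^n$ and $g$ is smooth, any $H^k$ norm may be used instead.
\end{proposition}

The consequences follow from the first assertion: if $\Gamma_{a_i}f\rightharpoonup g$, then $S_\tau\Gamma_{a_i}f\to S_\tau g$ strongly, and we take $\tau$ small. The rest of this section proves the first assertion.

\subsection{Projections}
\begin{lemma}\label{lem:proj}
Let $\cS\subset L^2(\Omega)$ be a closed subspace. Let $a_h(x)$ be positive scalar admissible coefficients and put $\mathcal E_h(v)=\int a_h|\nabla^mv|^2$. Suppose that, as $h\to0$,
\begin{enumerate}
\item[(a)] every weak $L^2$ limit of a sequence with bounded $\mathcal E_h(v_h)$ lies in $\cS$;
\item[(b)] every $v$ in a dense subset of $\cS$ is the $L^2$ limit of functions $v_h$ with $\mathcal E_h(v_h)\to0$.
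\end{enumerate}
Then the orthogonal projection onto $\cS$ belongs to $\cG$.
\end{lemma}

\begin{proof}
The propagator $T_h=\Gamma_{a_h}$ is self-adjoint. The spectral theorem gives $\mathcal E_h(T_hf)\le\|f\|_2^2$ and $\|T_hv-v\|_2^2\le\mathcal E_h(v)$. By (a), any weak limit $w$ of $T_hf$ lies in $\cS$. By (b), $T_hv\to v$ for $v\in\cS$. Hence $\langle w,v\rangle=\lim\langle f,T_hv\rangle=\langle f,v\rangle$.
\end{proof}

Let $\Omega=B$ be a cube. A \emph{configuration} $\sigma$ is a finite family of distinct hyperplanes $H_j=\{l_j=0\}$ meeting $B$, where $l_j(x)=x\cdot\xi_j-s_j$ and $|\xi_j|=1$. For $m=1$, let $\cS_\sigma$ be the space of functions that are constant on each component of $B\setminus\bigcup H_j$. In class (A), let
\[
\cS_\sigma=\cP+\operatorname{span}\{(l_j)_+^{m-1}\}.
\]
This space does not depend on the signs of the $l_j$. Its generators $(l_j)_+^{m-1}$ are independent modulo $\cP$, and they are $C^1$ functions of $(\xi_j,s_j)$ with values in $L^2(B)$. So in class (A) the orthogonal projection $P_\sigma$ onto $\cS_\sigma$ is $C^1$ in $\sigma$ for the operator norm.

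\begin{lemma}\label{lem:hinge}
$P_\sigma\in\cG$ for every configuration $\sigma$.
\end{lemma}

\begin{proof}
In class (A) we may assume by continuity that no three hyperplanes contain a common affine subspace of codimension two. Let $a_h=h^2$ within distance $h$ of $\bigcup H_j$, and $a_h=1/h$ elsewhere.

For (b), extend $v\in\cS_\sigma$ to a function of the same form on $\R^n$ and mollify at scale $h$. Then $\nabla^mv_h$ is $O(1/h)$ and vanishes where $a_h=1/h$. So $\mathcal E_h(v_h)=O(h)$.

For (a), let $\varphi\in C_c^\infty(B)$ be a tensor field vanishing on $\bigcup H_j$. Then $\int|\varphi|^2/a_h=O(h)$, so by Cauchy--Schwarz the limit $v$ satisfies $\langle\nabla^mv,\varphi\rangle=0$. In particular $v$ agrees with an element of $\cP$ on each component. This settles the case $m=1$.

Let $m\ge2$. Near a point lying on only one hyperplane, say $\{x_1=0\}$, we have $v=p+1_{\{x_1>0\}}\sum_{k<m}x_1^kp_k(x')$ with $\deg p_k\le m-1-k$. The condition $x_1\partial_1^mv=0$ forces $p_k=0$ for $k<m-1$. Thus the polynomial jumps by $\beta\,l_j^{m-1}$, with a constant $\beta$, across each face contained in $H_j$. Going around a crossing of $H_j$ and $H_k$ gives $(\beta_j'-\beta_j)l_j^{m-1}=(\beta_k'-\beta_k)l_k^{m-1}$, and both sides must vanish. So $\beta$ takes a single value $\beta_j$ on $H_j\cap B$, and $v-\sum\beta_j(l_j)_+^{m-1}\in\cP$.
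\end{proof}

There are configurations for which $P_\sigma$ tends strongly to the identity. For $m=1$ take fine grids. In class (A), Taylor's formula shows that the closed span of all $\cS_\sigma$ contains every smooth function of $x\cdot\xi$, hence all trigonometric functions.

\medskip\noindent\textbf{Reduction.} In (A)--(C), on a cube, it suffices to prove Proposition \ref{prop:steer} for $f,g\in\cS_\sigma$, with $\sigma$ running through such a sequence. Indeed, if $\|g\|_2<\|f\|_2$, then eventually $P_\sigma g\preceq P_\sigma f$, so $f\leadsto P_\sigma f\leadsto P_\sigma g\to g$. If the norms are equal, let $p$ be the common projection of $f$ and $g$ onto $\cP$. Either $f=g=p$, or we approximate $g$ by $p+\theta(g-p)$ with $\theta<1$.

\subsection{Real equations of higher order}
We work in class (A) on a cube. Let $V_\sigma=\cS_\sigma\ominus\cP$.

\begin{lemma}\label{lem:zeno}
Let $\sigma(\tau)$, $0\le\tau\le1$, be a piecewise $C^1$ path of configurations and put $P=P_{\sigma(\tau)}$. Solving $\dot v=\dot Pv$ defines an isometry $U:\cS_{\sigma(0)}\to\cS_{\sigma(1)}$, $v(0)\mapsto v(1)$, which fixes $\cP$. Along the way $v\in\cS_\sigma$ and $\dot v\perp\cS_\sigma$. Moreover $UP_{\sigma(0)}\in\cG$.
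\end{lemma}

\begin{proof}
From $\dot P=\dot PP+P\dot P$ we see that $w=(1-P)v$ solves $\dot w=-\dot Pw$, so $w=0$. Then $P\dot v=P\dot PPv=0$, so $\|v\|_2$ is constant. Also $\dot P$ vanishes on $\cP$. On each $C^1$ piece,
\[
P(\tau+h)v(\tau)=v(\tau)+h\dot Pv(\tau)+o(h)=v(\tau+h)+o(h)
\]
uniformly. Projections are contractions, so the errors add up to $o(1)$ along a fine partition. The ordered products of the $P(\tau)$ therefore converge to $UP_{\sigma(0)}$, and Lemma \ref{lem:hinge} applies.
\end{proof}

Reversing the path inverts $U$. Let $\operatorname{Hol}(\sigma)\subset O(V_\sigma)$ be the closure of the group of maps given by loops at $\sigma$.

\begin{lemma}\label{lem:hol}
If $\sigma$ has $J\ge2$ hyperplanes, then $\operatorname{Hol}(\sigma)\supset SO(V_\sigma)$.
\end{lemma}

\begin{proof}
Up to ordering, any two configurations of $J$ hyperplanes are joined by a smooth path. This is clear for $n=1$. For $n\ge2$ it holds because the hyperplanes meeting $B$ form a connected manifold of dimension $n$. So the groups $\operatorname{Hol}(\sigma)$ are conjugate under isometries, and it suffices to treat one configuration.

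Take $H_j=\{x_1=s_j\}$ with $s_1<\dots<s_J$. Write $\psi_s=(x_1-s)_+^{m-1}$, $\psi_s'=\partial_s\psi_s$ and
\[
r_j=(1-P_\sigma)\psi'_{s_j}.
\]
By Lemma \ref{lem:gram} in the Appendix, we can choose the $s_j$ so that $\langle r_j,r_{j+1}\rangle\ne0$ for all $j<J$. Let $b_j\in V_\sigma$ represent the functional on $\cS_\sigma$ that gives the coefficient of $\psi_{s_j}$. The $b_j$ form a basis of $V_\sigma$.

For nearby parameters $s$, the spline space is the graph of a map $Y(s):\cS_\sigma\to\cS_\sigma^\perp$. This map is $C^1$ in $s$ and vanishes at the base point, where its partial derivatives are $Y_jv=\langle v,b_j\rangle r_j$. For $v=c+Yc$, the condition that $\dot v$ be orthogonal to the graph reads
\[
\dot c=-(1+Y^*Y)^{-1}Y^*\dot Yc .
\]
Transport around a square of side $\eps$ in the $(s_i,s_j)$-plane is therefore
\[
1-\oint Y^*dY+O(\eps^4)=1-\eps^2(Y_i^*Y_j-Y_j^*Y_i)+o(\eps^2)=1-\eps^2\langle r_i,r_j\rangle\,b_i\wedge b_j+o(\eps^2),
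\]
where $(x\wedge y)v=\langle y,v\rangle x-\langle x,v\rangle y$. Raise this to the power $\lfloor\tau/\eps^2\rfloor$ and let $\eps\to0$. It follows that the Lie algebra of $\operatorname{Hol}(\sigma)$ contains every $b_j\wedge b_{j+1}$. The identity
\[
[x\wedge y,\,y\wedge z]=|y|^2\,x\wedge z-\langle x,y\rangle\,y\wedge z-\langle y,z\rangle\,x\wedge y
\]
and induction on $k-j$ show that it contains every $b_j\wedge b_k$. These span $\mathfrak{so}(V_\sigma)$.
\end{proof}

Now let $f,g\in\cS_\sigma$ with $g\preceq f$. If the norms are equal, Lemmas \ref{lem:zeno} and \ref{lem:hol} give $f\leadsto g$. Otherwise remove one hyperplane to get $\sigma'$. Rotate the $V_\sigma$-component of $f$ to obtain $f'$ with $\|P_{\sigma'}f'\|_2=\|g\|_2$. Then $f\leadsto f'\leadsto P_{\sigma'}f'\leadsto g$.

\subsection{Complex equations and symmetric systems}
We work in (B) or (C) on a cube $B$, divided into at least three congruent cubic cells of side $d$. Let $\cS$ be the space of functions with a constant value $u_C$ on each cell $C$, and let $P\in\cG$ be the projection onto it.

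\begin{lemma}\label{lem:collision}
Let $C,C'$ be cells with a common face $F$, and let $c$ be a coefficient value in the class. Let $T:\cS\to\cS$ multiply $[u]=u_{C'}-u_C$ by $e^{-c}$, and keep $u_C+u_{C'}$ and all other values. Then $TP\in\cG$.
\end{lemma}

\begin{proof}
Say $F\subset\{x_1=0\}$, with $C'$ on the side $x_1>0$. Let $N_h$ be the $h$-neighbourhood of the grid hyperplanes meeting $B$. Let $F_h'$ be the set of points of $F$ at distance more than $h$ from its relative boundary (all of $F$ if $n=1$), and let $F_h=(-h,h)\times F_h'$. Put
\[
a_h=hdc\ \text{ on }F_h,\qquad a_h=h^2\ \text{ on }N_h\setminus F_h,\qquad a_h=1/h\ \text{ elsewhere.}
\]
Let $u_h$ be the solution with datum $f$. Along a subsequence, $\Gamma_{a_h}\to T'\in\cG$ and $u_h\rightharpoonup u$ in $L^2((0,1)\times B)$. By \eqref{eq:energy}, $u(t)\in\cS$ for almost every $t$.

Given $v\in\cS$, extended as in Lemma \ref{lem:hinge}, let $v_h(x)$ be its average over $x+(-h,h)^n$. Then $\nabla v_h$ vanishes off $N_h$ and is $O(1/h)$. On $F_h$ its only nonzero component is $\partial_1v_h=[v]/2h$. By \eqref{eq:weak} and \eqref{eq:energy},
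\[
\langle u_h(t)-f,v_h\rangle=-\frac d2\int_0^t\!\!\int_{F_h}c\,\partial_1u_h\cdot[v]+O(h^{1/2}).
\]
Choose $\zeta\in C_c^\infty(-d/2,d/2)$ equal to $1$ near $0$. Since $a_h=1/h$ on $\{h<|x_1|<d/2\}\times F_h'$, we have, in $L^2(0,1)$,
\[
\int_{F_h}\partial_1u_h=-\int_{\R\times F_h'}\zeta'(x_1)u_h+O(h^{1/2})\rightharpoonup d^{n-1}[u].
\]
Thus $Pu_h(t)$ converges to the solution in $\cS$ of $\langle\dot u,v\rangle=-\frac12d^n\,c[u]\cdot[v]$ with $u(0)=Pf$. Its value at time $1$ is $TPf$. Hence $TP=PT'\in\cG$.
\end{proof}

Limits of products of the maps $e^{-c}$ take a given $w\in E$ to any $w'$ with $|w'|\le|w|$. This is obvious in (B). In (C), orthogonal projections onto lines are such limits. Projecting successively onto $M$ lines at angles $\theta/M$ rotates $w$ by $\theta$ and multiplies its length by $\cos^M(\theta/M)\to1$. Scalar values of $c$ then shorten it.

So we may replace the values on two adjacent cells by any pair with the same sum and a difference that is not longer. We call this a \emph{collision}. Exchanging the two values is a collision, so any two cells can collide.

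Let $f,g\in\cS$ have the same mean and norm. Suppose first that the values of $g$ are distinct and that no three are collinear. Choose $u$ maximizing $\langle u,g\rangle$ on the compact set $\{u\in\cS\cap\cG f:\|u\|_2=\|f\|_2\}$. No norm-preserving collision increases $\langle u,g\rangle$. Therefore
\[
u_C-u_{C'}=\nu_{CC'}(g_C-g_{C'}),\qquad\nu_{CC'}\ge0,
\]
for all pairs of cells. Summing around a triangle and using non-collinearity shows that all $\nu_{CC'}$ are equal. Since the means and norms agree, $u=g$. Such $g$ are dense because $\dim E\ge2$, so $f\leadsto g$ in general.

If $\|g\|_2<\|f\|_2$, first pass to a state that differs from its mean on only two cells. Then lower the norm to $\|g\|_2$ by one collision, and pass to $g$.

\subsection{Real equations of second order}
In class (D) we treat the cube and the torus together. For a set $A\subset\Omega$ of positive measure, let $P_A$ replace a function by its mean on $A$ and leave it unchanged elsewhere.

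If $A$ is open and connected and $|\partial A|=0$, then $P_A\in\cG$. This follows from Lemma \ref{lem:proj} with $a_h=1/h$ on $A$ and $a_h=h$ elsewhere; in (b) use constants plus smooth functions vanishing near $\overline A$. Since $n\ge2$, any finite union of boxes can be made connected by adding arbitrarily thin tubes. Hence $P_A\in\cG$ for such unions as well.

Suppose that $u$ is constant on each of two disjoint boxes $A,A'$ of equal measure. We claim that the two values can be exchanged. We may assume that they are $0$ on $A$ and $1$ on $A'$. Split the boxes into $M$ equal parts $A_i$ and $A_j'$, and apply $P_{A_i\cup A_j'}$ for all $(i,j)$ in lexicographic order. The common value after the step $(i,j)$ satisfies
\[
x_{i,j}=\tfrac12(x_{i,j-1}+x_{i-1,j}),\qquad x_{i,0}=0,\quad x_{0,j}=1.
\]
So $x_{i,j}$ is the probability that a walk from $(i,j)$, which lowers a randomly chosen coordinate at each step, reaches $i=0$ before $j=0$. The final values are $x_{i,M}$ on $A_i$ and $x_{M,j}$ on $A_j'$. By the law of large numbers they tend to $1$ and $0$, uniformly for $i,j\le(1-\eps)M$. The claim follows as $M\to\infty$.

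Let $P\in\cG$ average over each cell of a grid. Exchanging a fraction $\theta$ of two cells and applying $P$ realizes the map $(1-\theta)I+\theta\Pi$ on step functions. If $g\preceq f$, write $g=\Theta f$ by (R3). The second part of (R3) gives $f\leadsto Pf\leadsto P\Theta Pf$, and the last function tends to $g$ as the grid is refined.

\subsection{The torus}
It remains to treat (A)--(C) on $\T^n$. If $f$ is constant there is nothing to prove. Otherwise we may assume $\|g\|_2<\|f\|_2$, by approximation.

Let $B^1,\dots,B^{2^n}$ be the products of the intervals $(-\frac14,\frac54)$ and $(\frac34,\frac94)$. They cover $\T^n$ and all contain $B^0=(\frac34,\frac54)^n$. Apply Lemma \ref{lem:leak} to the periodic copies of one $B^i$. Together with the result on cubes, it shows that
\begin{equation}\label{eq:move}
h\leadsto h'\quad\text{whenever }h'-h\in L_0^2(B^i)\text{ for some }i\text{ and }\|h'\|_2\le\|h\|_2 .
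\end{equation}
Every function of mean zero has the form $\dv_mW$ with $W\in H^m(\T^n)$. By a partition of unity it is a sum of elements of the spaces $L_0^2(B^i)$. In particular, $f$ has a nonzero orthogonal projection $d_0$ onto one of them. Then $f'=f-d_0$ satisfies $\|f'\|_2<\|f\|_2$. Write $g-f'=\sum d_i$ with $d_i\in L_0^2(B^i)$.

Let $h_0=f$ and $h_1=f'$, and continue by adding $d_1/M,\dots,d_{2^n}/M$ cyclically, $M$ times. The sequence ends at $g$. For large $M$ it stays close to the segment from $f'$ to $g$, so $\|h_j\|_2\le\|f\|_2$ for all $j$. Choose a unit vector $\varphi\in L_0^2(B^0)$ orthogonal to $f$ and to all $d_i$, $i\geq0$. The functions
\[
h_j+\big(\|f\|_2^2-\|h_j\|_2^2\big)^{1/2}\varphi
\]
all have norm $\|f\|_2$, and consecutive ones are related by \eqref{eq:move}. A last application of \eqref{eq:move} removes the multiple of $\varphi$. Proposition \ref{prop:steer} is proved. \qed

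\section{Steering with uniform ellipticity}\label{sec:step}

For $z\in\Z^n$ let $Q_z=z+[-\frac12,\frac12]^n$ and $B_z=z+(-\frac34,\frac34)^n$. Fix a partition of unity $\chi_z=\chi(\cdot-z)\in C_c^\infty(B_z)$. Fix also $\phi\in C_c^\infty((-\frac14,\frac14)^n;E)$, orthogonal to $\cP$, with $\|\phi\|_q=1$, and put $\phi_z=\phi(\cdot-z)$. Then $\phi_z$ vanishes on $B_{z'}$ for $z'\ne z$.

A positive sequence $e=(e_z)$ is \emph{slow} if $e_z\le2e_{z'}$ whenever $|z-z'|_\infty=1$. For such $e$ define
\[
[\Psi]_e=\sup_ze_z^{-1}\|\Psi\|_{C^{m+1}(Q_z)},\qquad[\Psi]_{e,0}=\sup_ze_z^{-1}\|\Psi\|_{L^2(Q_z)}.
\]
The decay of the kernel of $S_\tau$ gives, for $0<\tau\le1$ and with constants independent of $e$,
\begin{equation}\label{eq:smooth}
[S_\tau\Psi]_e\le C[\Psi]_e,\qquad[S_\tau\Psi]_e\le C_\tau[\Psi]_{e,0}.
\end{equation}
It also shows that $S_\tau:\cH\to C^{m+1}(Q_z)$ is compact.

\begin{proposition}\label{prop:step}
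There is $\eps_0>0$ such that for all $M_0\ge1$ and $\eta>0$ there is $K$ with the following property. Let $e$ be slow, and let $b\in C^{2m+1}(\R^n)$, $W\in C^{m+1}(\R^n)$ and $w_z\in C_c^{2m+1}(B_z)\cap L_0^2(B_z)$ satisfy
\[
[\nabla^mb]_e\le\eps_0,\qquad[W]_e\le\eps_0,\qquad\|w_z\|_q\le\eps_0e_z,\qquad\|w_z\|_{C^{2m+1}}\le M_0e_z .
\]
Then there are a $K$-admissible $a$ and a tensor field $W'$ with $[W']_e\le\eta$ and
\[
\Gamma_a\Big(b+\sum_ze_z\phi_z+\dv_mW\Big)=b+\sum_zw_z+\dv_mW'.
\]
If the data are $L\Z^n$-periodic with $L$ even, then so are $a$ and $W'$.
\end{proposition}

\begin{proof}
We use three small parameters $\tau$, $\eta_1$ and $\delta$, to be chosen in this order.

\step{1} \emph{Intermediate states.} Let $Z_1,\dots,Z_{2^n}$ be the residue classes of $\Z^n$ modulo $2$. For each $j$, the cubes $B_z$ with $z\in Z_j$ have disjoint closures. Put
\[
d_z=w_z-e_z\phi_z-\dv_m(\chi_zW)\in L_0^2(B_z).
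\]
Let $v_0$ be the initial datum in the statement and $v_j=v_{j-1}+\sum_{z\in Z_j}d_z$. The last of these functions is $v_*=b+\sum w_z$.

Let $p_z\in\cP$ be the Taylor polynomial of $b$ at $z$. For $z\in Z_j$, slowness and the hypotheses give
\[
\|v_{j-1}-p_z-e_z\phi_z\|_{L^q(B_z)}+\|v_j-p_z\|_{L^q(B_z)}\le C\eps_0e_z .
\]
Fix $\eps_0$ with $C\eps_0\le\eps_*$, where $\eps_*$ is given by Lemma \ref{lem:small} for $\phi$ on $B_0$. Consider the pairs
\[
e_z^{-1}(v_{j-1}-p_z,\;v_j-p_z)(z+\cdot)\qquad\text{on }B_0 .
\]
They satisfy the hypotheses of that lemma, and they are bounded in $C^1$ by $CM_0$. So they lie in a compact subset of $L^2(B_0)^2$ which depends only on $M_0$ and consists of pairs $(f,g)$ with $g\preceq f$.

The condition $\|\Gamma_af-g\|_2<\eta_1$ is open in $(f,g)$. By Proposition \ref{prop:steer} there is therefore a \emph{finite} list of admissible coefficients on $(0,1)\times B_0$, depending only on $M_0$ and $\eta_1$, such that every pair in the compact set satisfies this condition for some member of the list. Assign to each $z$ the first member that works. This defines a schedule of length $2^n$, in which the cubes $B_z$ with $z\in Z_j$ are active at step $j$.

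\step{2} \emph{The error for $\delta=0$.} Let $\mathcal N(\gamma)$ be the set of sums $\sum\rho_z$ with $\rho_z\in L_0^2(B_z)$ and $\|\rho_z\|_2\le\gamma e_z$. Let $T_j$ be the $j$-th step of the schedule with $\delta=0$. Since propagators on cubes fix $\cP$, Step 1 gives $T_jv_{j-1}-v_j\in\mathcal N(\eta_1)$. By \eqref{eq:energy}, $T_j-1$ maps $\mathcal N(\gamma)$ into $\mathcal N(C\gamma)$. Hence $\Gamma^0v_0-v_*\in\mathcal N(C\eta_1)$.

By the Poincar\'e inequality and the Riesz representation theorem, each $\rho\in L_0^2(B_0)$ equals $\dv_m$ of a field that is supported in $\overline{B_0}$, depends linearly on $\rho$, and has $L^2$ norm at most $C\|\rho\|_2$. Therefore
\[
\Gamma^0v_0=v_*+\dv_mW_1,\qquad[W_1]_{e,0}\le C\eta_1 .
\]

\step{3} \emph{Restoring ellipticity.} We run the schedule with $\delta>0$ and then apply $S_\tau$. By \eqref{eq:flux}, $S_\tau\Gamma^\delta v_0=v_*+\dv_mW'$, where
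\begin{equation}\label{eq:W}
W'=(-1)^{m+1}\int_0^\tau S_t\nabla^mv_*\,dt+S_\tau W_1+S_\tau(\Phi^\delta-\Phi^0)v_0 .
\end{equation}
By \eqref{eq:smooth}, the first two terms have $[\,\cdot\,]_e$ at most $CM_0\tau$ and $C_\tau\eta_1$. Choose $\tau$, and then $\eta_1$, so that each is at most $\eta/3$. This fixes the finite list.

We claim that for some $\delta>0$ the third term is at most $\eta/3$ for all data. Otherwise there are $\delta_i\to0$, data, and points $z_i$ at which the bound fails. After translating by even vectors and passing to a subsequence, $z_i=z$ is fixed. Divide the data by $e_z$, and subtract $p_z$ from $v_0$, which does not change the fluxes. By slowness and Taylor's formula, the resulting functions $f_i$ are bounded by $C3^{|x|}$. So they are bounded in $\cH$.

Pass to a subsequence along which $f_i$ converges weakly and the member of the list assigned to each cube is eventually constant. Apply Lemma \ref{lem:leak} once with $\delta_i$ and once with $0$. It gives $(\Phi_i^{\delta_i}-\Phi_i^0)f_i\rightharpoonup0$ in $\cH$. By the compactness of $S_\tau$, the third term tends to zero in $C^{m+1}(Q_z)$. This is a contradiction.

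Finally, $S_\tau\Gamma^\delta=\Gamma_a$, where the ellipticity of $a$ depends only on the list, $\delta$ and $\tau$. All choices commute with even translations, which gives the last assertion.
\end{proof}

\section{Exact steering}\label{sec:exact}

\subsection{The iteration}
Let $g\in X^s$, on $\R^n$ or on $\T^n$. Fix a small $\eps_1\in(0,1)$, to be specified in Step 3 in terms of $\eps_0$ only. Then fix a large odd integer $R$, to be specified in Step 2 in terms of $\eps_1$, $n$ and $s$. Put
\[
D_kh(x)=R^{-kn/q}h(R^{-k}x),
\]
which preserves $L^q$ norms. In the periodic case, all objects at level $k$ are $2R^k\Z^n$-periodic, and norms are taken over one period. We call $y\in\Z^n$ a \emph{child} of $z$ if $Q_y\subset RQ_z$. Each $y$ has exactly one parent, and each $z$ has $R^n$ children.

\step{1} \emph{Decomposition of $g$.} Let $\vartheta$ be smooth and even, with $\vartheta=1$ for $|\xi|\le1$ and $\vartheta=0$ for $|\xi|\ge2$. Define
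\[
\widehat{g_k}=\vartheta(R^{-k}\xi)\,\hat g,\qquad b_k=D_kg_k,\qquad G_k=\nabla^m\Delta^{-m}D_k(g_{k+1}-g_k).
\]
Then $g_k\to g$ in $L^q$, and $D_1(b_k+\dv_mG_k)=b_{k+1}$. Both $\nabla^mb_k$ and $G_k$ arise from $D_kg$ by fixed Fourier multipliers in $C_c^\infty$ that vanish at the origin. So each of their $W^{j,q}$ norms is $O(R^{-ks})$. By the Sobolev embedding on cubes there are positive numbers $c_{k,z}$ with
\[
\|\nabla^mb_k\|_{C^{m+1}(Q_z)}+\|G_k\|_{C^{3m+1}(B_z)}\le c_{k,z},\qquad\|c_k\|_{\ell^q}\le C_{g,R}R^{-ks}.
\]

\step{2} \emph{Amplitudes of the packets.} We construct slow sequences $e_k\in\ell^q$ and a number $\theta=\theta(R,\eps_1)>0$ such that
\begin{equation}\label{eq:fuel}
c_{k,z}\le\eps_1e_{k,z},\qquad\big\|(e_{k+1,y})_{y\text{ child of }z}\big\|_{\ell^q}\le\eps_1e_{k,z},\qquad e_{k+1,y}\ge\theta e_{k,z}\ \text{ for each child $y$ of $z$}.
\end{equation}
If $q=\infty$, take $e_{k,z}=\eps_1^{-1}C_{g,R}R^{-ks}$ and choose $R$ with $R^{-s}\le\eps_1$.

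If $q=2$, define operators on nonnegative sequences by
\[
(\mathcal Mh)_z=2\eps_1^{-2}\sum_{z'}4^{-|z-z'|_\infty}h_{z'},\qquad(\Sigma h)_z=\sum_{y\text{ child of }z}h_y .
\]
The norm of $\mathcal M$ on $\ell^1$ does not depend on $R$, and $\Sigma$ preserves the $\ell^1$ norm. Choose $R$ with $\|\mathcal M\|R^{-2s}\le\frac12$. Then
\[
h_k=\sum_{j\ge0}(\mathcal M\Sigma)^j\mathcal M(c_{k+j}^2)
\]
converges in $\ell^1$ and satisfies
\[
h_k=\mathcal M(c_k^2+\Sigma h_{k+1})\ge2\eps_1^{-2}(c_k^2+\Sigma h_{k+1}).
\]
Set $e_0^2=h_0$ and $e_{k+1,y}^2=h_{k+1,y}+\frac12\eps_1^2R^{-n}e_{k,z}^2$, where $z$ is the parent of $y$. This gives \eqref{eq:fuel}. Neighbouring entries of $h_k$ differ by a factor at most $4$, and the parents of neighbours are equal or neighbours. So every $e_k$ is slow.

In both cases \eqref{eq:fuel} implies $\|e_k\|_{\ell^q}\le\eps_1^k\|e_0\|_{\ell^q}$.

\step{3} \emph{Passing to the next scale.} Say that a function $v$ is \emph{at level $k$} if
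\begin{equation}\label{eq:level}
D_kv=b_k+\sum_ze_{k,z}\phi_z+\dv_mW\qquad\text{for some $W$ with }[W]_{e_k}\le\eps_0 .
\end{equation}
For such $v$ we apply Proposition \ref{prop:step} with $e=e_k$, $b=b_k$ and
\[
w_z=\dv_m(\chi_zG_k)+\sum_{y\text{ child of }z}e_{k+1,y}\,D_1^{-1}\phi_y .
\]
The functions $D_1^{-1}\phi_y$ have disjoint supports in $Q_z$, have unit $L^q$ norm, and are orthogonal to $\cP$. Hence $w_z\in L_0^2(B_z)$, and \eqref{eq:fuel} gives
\[
\|w_z\|_q\le C\eps_1e_{k,z},\qquad\|w_z\|_{C^{2m+1}}\le CR^{2m+1+n}e_{k,z},
\]
with $C\geq1$ independent of $R$. We fix $\eps_1$ so that $C\eps_1\le\eps_0$. The proposition then applies with $M_0=CR^{2m+1+n}$ and $\eta=\theta R^{-m}\eps_0$. After applying $D_1$, its output is
\[
b_{k+1}+\sum_ye_{k+1,y}\phi_y+\dv_m(R^mD_1W').
\]
By the last inequality in \eqref{eq:fuel}, $[R^mD_1W']_{e_{k+1}}\le R^m\eta/\theta=\eps_0$.

Parabolic scaling does not change the values of a coefficient. We have therefore shown that a function at level $k$ can be steered to one at level $k+1$ in time $R^{-2mk}$. The coefficient is $K$-admissible with $K$ independent of $k$ and $g$.

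\step{4} \emph{The limit.} Start at some level $k_0$ and concatenate these coefficients. The result is $K$-admissible on $(0,T)$, where $T=\sum_{k\ge k_0}R^{-2mk}<\infty$. At the time $t_k$ when level $k$ is reached,
\[
\|u(t_k)-g_k\|_q\le C\|e_k\|_{\ell^q}\to0 .
\]
Since $u$ is continuous on $[0,T]$ with values in $\cH$, we conclude that $u(T)=g$.

\subsection{Proofs of the main results}
Let $g^{(k)}=D_k^{-1}(b_k+\sum_ze_{k,z}\phi_z)$. This function is smooth and at level $k$, and $g^{(k)}\to g$ in $L^q$.

\begin{proof}[Proof of Theorem \ref{thm:space}(i)]
Take $f=g^{(0)}$. All its derivatives lie in $L^q$. Step 4 steers $f$ to $g$ in a time $T\in(1,2)$, which we rescale to $1$. If $g\ne0$ then clearly $f\ne0$, and if $g=0$ then $f=\sum e_{0,z}\phi_z\ne0$.
\end{proof}

\begin{proof}[Proof of (ii)$\Rightarrow$(i) in Theorem \ref{thm:torus}]
If $f$ is constant, then $g=f$ and any coefficient will do. Otherwise write
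\[
g^{(k)}=\mu^{-1}\big(\bar g+\mu(g-\bar g)\big)+(1-\mu^{-1})\Big(\bar f+\frac{g^{(k)}-g}{1-\mu^{-1}}\Big).
\]
The function $g^{(k)}-g$ has mean zero and tends to zero in $L^q$. By Lemma \ref{lem:small}, applied to $f-\bar f$, the last bracket is $\preceq f$ for large $k$. By convexity, $g^{(k)}\preceq f$. Fix such a $k$.

By Proposition \ref{prop:steer} there is an admissible $a_1$ for which $\rho=\Gamma_{a_1}f-g^{(k)}$ is as small as we like in any given Sobolev norm. Since $\rho$ has mean zero, $D_k\rho=\dv_mW$ with $W=\nabla^m\Delta^{-m}D_k\rho$. The periodic sequence $e_k$ has a positive minimum, so we can arrange that $[W]_{e_k}\le\eps_0$. Thus $\Gamma_{a_1}f$ is at level $k$, and Step 4 steers it to $g$ with a periodic coefficient. Concatenate the two coefficients and rescale time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ubc}]
We may assume $p_0<\infty$. Let $g$ be $|x|^{-n/p_0}$ times an $E$-valued test function that does not vanish at $0$. Then $g\in H^s$ for $0<s<n/2-n/p_0$, but $g\notin L^p$ for $p\ge p_0$. Theorem \ref{thm:space} gives an admissible $a$ and $f\in L^2\cap L^\infty$ with $\Gamma_af=g$. So $\Gamma(1,0)=\Gamma_a$ is unbounded on $L^p$ for $p\ge p_0$.

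For $1<t<2$ use the coefficient $a(2-t,x)^*$, which lies in the same class, and for $t>2$ use $1$. Then $\Gamma(2,1)=\Gamma_a^*$, and the second assertion follows by duality.
\end{proof}

\section{Appendix}

We keep the notation of Lemma \ref{lem:hol} and write $B=I\times B'$, with $I$ an interval.

\begin{lemma}\label{lem:gram}
For every $J\ge2$ there are $s_1<\dots<s_J$ in $I$ such that $\langle r_j,r_{j+1}\rangle\ne0$ for all $j<J$.
\end{lemma}

\begin{proof}
On the convex set $\{s_1<\dots<s_J\}\subset I^J$, the inner products between monomials, the $\psi_{s_i}$ and the $\psi_{s_i}'$ are polynomials in the $s_i$. Hence $\langle r_j,r_{j+1}\rangle$ is a rational function. It suffices to show, for each $j$ separately, that it is not identically zero.

Fix $s_j=s$ and all $s_i$ with $i\neq j,j+1$. Let $s_{j+1}=s+h$ with $h\downarrow0$. The function $\psi^h=(\psi_{s+h}-\psi_s)/h$ lies in $\cS_\sigma$, so
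\[
r_j=(1-P_\sigma)(\psi_s'-\psi^h),\qquad r_{j+1}=(1-P_\sigma)(\psi_{s+h}'-\psi^h).
\]
Use $\psi^h$ in place of $\psi_{s+h}$ as a basis vector of $\cS_\sigma$. The basis then converges to a linearly independent family. Hence $P_\sigma$ converges in norm to the projection $P'$ onto the span of $\cP$, of $\psi_s'$, and of the $\psi_{s_i}$ with $i\ne j+1$.

If $m\ge3$, then $s\mapsto\psi_s$ is $C^2$ with values in $L^2$, and
\[
\psi_s'-\psi^h=-\tfrac h2\psi_s''+o(h),\qquad\psi_{s+h}'-\psi^h=\tfrac h2\psi_s''+o(h).
\]
The range of $P'$ consists of $C^{m-3}$ functions, and $\psi_s''$ is not such a function. Therefore
\[
h^{-2}\langle r_j,r_{j+1}\rangle\to-\tfrac14\|(1-P')\psi_s''\|_2^2<0 .
\]

If $m=2$, put $y=(x_1-s)/h$. On the slab $\{0<y<1\}$ we have $\psi_s'-\psi^h=y-1$ and $\psi_{s+h}'-\psi^h=y$, and both functions vanish elsewhere. Their inner product is $-|B'|h/6$, where $|B'|=1$ if $n=1$. After division by $h^{1/2}$ they tend weakly to zero. Since $P'$ has finite rank, their images under $P_\sigma$ are $o(h^{1/2})$. Therefore $h^{-1}\langle r_j,r_{j+1}\rangle\to-|B'|/6<0$.
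\end{proof}

\end{document}
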